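\documentclass[prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Fractal eigenstates and critical statistics in the logarithmically kicked rotor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the kicked rotor with a logarithmic singularity of strength $\epsilon$ and
independent uniform rotation phases. Numerics and field theory place it at an Anderson
transition, although its hopping is not random and is of a kind in which screening can
suppress criticality. We prove that it is critical for all small $\epsilon\neq0$. The
information dimension of the eigenstates obeys $c\epsilon^2\le D_1\le C|\epsilon|$, the level
compressibility averaged over scales lies strictly between the Wigner--Dyson and Poisson
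values, and the spectrum on the infinite lattice is purely singular continuous. At every kick
strength the compressibility is at least $c/(1+|\epsilon|)$, the eigenstates are not ergodic,
and there is no absolutely continuous spectrum. The lower bound on $D_1$ comes from pairs of
resonances, which produce a complex zero of a scattered wave at each length scale.
\end{abstract}
\maketitle

At an Anderson transition the eigenstates are neither localized nor uniformly spread
\cite{evers}. In a one-dimensional system of $N$ sites their entropy grows as $D_1\log N$ with
$0<D_1<1$. The level compressibility $\chi$ lies between the Wigner--Dyson value $0$ and the
Poisson value $1$. The usual kicked rotor shows none of this, since it behaves like a
disordered chain with short-range hopping \cite{fishman}. Hopping that decays as the inverse
distance is marginal \cite{levitov}, and with independent random amplitudes it gives a line
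of critical ensembles \cite{prbm}.

Garc\'{\i}a-Garc\'{\i}a and Wang \cite{ggw} observed that the kick $\epsilon\log|q|$ produces
such hopping, and they found multifractal eigenstates and critical statistics numerically.
Chen, Lemari\'e and Gong \cite{clg} confirmed multifractality numerically with the rotation
phases replaced by independent random ones. Chen and Liao \cite{cl} derived a sigma model for a
variant without time reversal and matched it to that of random hopping through two loops.
These results are not proofs, and the analogy with random hopping needs care. At weak coupling
the amplitudes of the rotor are close to $i\epsilon/2|x|$, with a common phase over many scales.
Correlated hopping of this kind is screened \cite{deng,nosov}, and for $1/|x|$ hopping the
numerics of Ref.~\cite{deng} did not decide between weak localization and criticality. The
rigorous results known to us concern summable hopping \cite{am,js} or random amplitudes
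\cite{fyy}. For deterministic marginal hopping at strong disorder, even the existence of a
model without pure point spectrum is stated as a conjecture in Ref.~\cite{js}.

In this letter we prove that the random-phase rotor is critical at weak coupling, and that it
is non-ergodic at every coupling. The main new step is the bound $D_1\ge c\epsilon^2$.

{\it Classical mechanics--}Let $v(q)=\log|q|+v_0(q)$, where $v_0$ is real, even and smooth on
the closed interval $[-\pi,\pi]$. This covers $\log|q|$ and $\log|2\sin(q/2)|$. The kick acts on
the momenta $x\in\Z$, or $x\in\Z/N\Z$, by convolution with
\[
S(x)=\int_{-\pi}^{\pi}e^{-i\epsilon v(q)+iqx}\frac{dq}{2\pi},\qquad
S_N(x)=\frac1N\sum_{l}e^{-i\epsilon v(q_l)+iq_lx}.
\]
Here $q_l=2\pi l/N\in[-\pi,\pi)$, and in the sum $v(0)$ means $v(2\pi/N)$. Both matrices are
unitary and symmetric. The evolution operator is $U=\omega S$ or $U=\omega S_N$, where $\omega$
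is diagonal with independent entries $\omega_x$, uniform on the unit circle. By complex
conjugation we may take $\epsilon>0$. The positive constants $c,C$ depend only on $v$, and
$C_\epsilon$ may also depend on $\epsilon$.

One integration by parts gives
$S(x)=\frac{i\epsilon}{\pi x}\int_0^\pi q^{-1-i\epsilon}\phi(q)\sin(qx)\,dq$, where
$\phi=(1+qv_0')e^{-i\epsilon v_0}$ is smooth and even. The endpoint expansion of this Fourier
integral \cite{erdelyi} yields, uniformly in $\epsilon\le1$,
\begin{equation}\label{kernel}
S(x)=\epsilon\left[\kappa|x|^{-1+i\epsilon}+\kappa'(-1)^xx^{-2}+O(|x|^{-3})\right],
\qquad \kappa=\tfrac i2+O(\epsilon),\quad\kappa'=O(1).
\end{equation}
The same holds for $S^{1/2}$, which denotes the kick of strength $\epsilon/2$. Comparing the
Riemann sum with the integral gives $|S_N(x)-S(x)|\le C(|x|+\log N)/N$ for $\epsilon\le1$.

Without interference the momentum is a random walk with jump probabilities $p(x)=|S_N(x)|^2$.
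This is a Cauchy flight, as in the classical map of Ref.~\cite{ggw}. For
$k\in(2\pi/N)\Z$ with $|k|\le\pi$,
\begin{equation}\label{classical}
1-\hat p(k)=\frac1{2N}\sum_l\big|e^{-i\epsilon v(q_l+k)}-e^{-i\epsilon v(q_l)}\big|^2
\le\beta|k|,\qquad \beta=C\min(\epsilon^2,\epsilon).
\end{equation}
Indeed, a term with $|q_l|\ge2|k|$ is at most $\min(4,C\epsilon^2k^2/q_l^2)$. The other terms
contribute at most $C\min(1,\epsilon^2)|k|$, because $\log^2|q|$ is integrable.

{\it Quantum mechanics--}Let $e^{i\theta_j}$ and $\Psi_j$ be the eigenvalues and normalized
eigenvectors of $\omega S_N$. The mean entropy and the form factor are
\[
{\cal H}_N=-\frac1N\E\sum_{j,x}|\Psi_j(x)|^2\log|\Psi_j(x)|^2,\qquad
K(t)=\frac1N\E|\tr U^t|^2 .
\]
The compressibility at resolution $\eta\in(0,1)$ is
\[
\chi_N(\eta)=\eta\sum_{t\ge1}K(t)(1-\eta)^{t-1}.
\]
It is the variance of the number of levels in a Lorentzian window of width of order $\eta$,
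divided by the value for independent levels. Put
$\chi_\epsilon=\max\{c/(1+\epsilon),1-C\epsilon\}$. We prove three statements, with
$\epsilon_0>0$ depending only on $v$.

1. For every $\epsilon>0$, every $N$ and all $\eta\le1/C_\epsilon$,
\[
\chi_\epsilon-\eta\le\chi_N(\eta)\le1,\qquad
{\cal H}_N\le(1-\chi_\epsilon)\log N+C_\epsilon .
\]

2. For $0<\epsilon\le\epsilon_0$ and $N\ge1/\eta$,
\[
\int_\eta^1\chi_N(s)\frac{ds}s\le(1-c\epsilon^2)\log\frac1\eta+C_\epsilon,\qquad
{\cal H}_N\ge c\epsilon^2\log N-C_\epsilon .
\]
Thus every limit point $D_1$ of ${\cal H}_N/\log N$ satisfies $c\epsilon^2\le D_1\le C\epsilon$.

3. On $\Z$, almost surely $U$ has no absolutely continuous spectrum. For
$0<\epsilon\le\epsilon_0$ its spectrum is almost surely purely singular continuous.

We use the language of scattering. For a symmetric matrix $M$ and diagonal $\omega$ with
$|\omega_x|\le1$, put $G=\omega(1-M\omega)^{-1}$ and $M^\omega=M+MGM$. A site with $\omega_x=0$
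is {\it open}: it absorbs whatever reaches it. Sites can be closed one after another, and
closing $y$ replaces $M_{ab}$ by
\begin{equation}\label{close}
M_{ab}+\frac{\omega_yM_{ay}M_{yb}}{1-\omega_yM_{yy}} .
\end{equation}
If $M$ is a contraction, flux conservation shows that $M^\omega$ restricted to the open sites
has norm at most $\|M\|$. For real $\psi$ define
${\cal E}_M(\psi)=\sum_a\psi_a^2-\sum_{a,b}|M_{ab}|^2\psi_a\psi_b$. For unitary $M$ this equals
$\frac12\|[\psi,M]\|_2^2$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. If a finite set $Y$
with $\|M_{YY}\|<1$ is closed with independent uniform phases, then
\begin{equation}\label{dirichlet}
\E\,{\cal E}_{M^\omega}(\psi1_{Y^c})\le{\cal E}_M(\psi).
\end{equation}
For $Y=\{y\}$, the mean square of (\ref{close}) is
$|M_{ab}|^2+|M_{ay}|^2|M_{yb}|^2/(1-|M_{yy}|^2)$. The left side of (\ref{dirichlet}) is
therefore the minimum of the right side over $\psi_y$. The general case follows by induction.
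This inequality is not new. The formula for the mean square is that of a voltage probe
\cite{buttiker}, and the energy comparison is used in Ref.~\cite{openai} for the planar
Anderson model.

Set $r=\sqrt{1-\eta}$ and $R=(1-rU)^{-1}$. Let $\sigma_x$ be the $xx$ entry of $(rS_N)^\omega$
with the site $x$ left open. The escape probability $\Gamma_x=1-|\sigma_x|^2$ lies in $[\eta,1]$
and does not depend on $\omega_x$. Schur complementation gives
\begin{equation}\label{ward}
R_{xx}=\frac1{1-\omega_x\sigma_x},\qquad
\eta\sum_y|R_{yx}|^2=\re(2R_{xx}-1)=\frac{\Gamma_x}{|1-\omega_x\sigma_x|^2}.
\end{equation}
The last expression has mean $1$ in $\omega_x$. Hence the $\omega_x$-average of the spectral
measure at $x$ is uniform. All three statements will follow from estimates on
\[
H(\eta)=-\E\log\Gamma_0 .
\]

{\it Level statistics--}Let $\Phi=-\log\det(1-rU)=\sum_t r^t\tr U^t/t$. Its $t$-th term is
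homogeneous of degree $t$ in $\omega$, so terms with different $t$ are orthogonal, and
\[
\sum_x\E[\bar\Phi\,\omega_x\partial_{\omega_x}\Phi]=N\sum_tK(t)r^{2t}/t .
\]
On the other hand, $\Phi+\log(1-\omega_x\sigma_x)$ does not depend on $\omega_x$. Each summand
on the left thus equals $\E\sum_n|\sigma_x|^{2n}/n=H(\eta)$, and
\begin{equation}\label{Hchi}
H(\eta)=\sum_t\frac{K(t)}t(1-\eta)^t=\int_\eta^1\chi_N(s)\frac{ds}s .
\end{equation}

Next we express $\chi_N$ through the intensity. Heuristic relations of this kind go back to
Ref.~\cite{ckl}. We have
\[
\sum_tK(t)r^{2t}=\sum_x\E\big[(R_{00}-1)\overline{(R_{xx}-1)}\big].
\]
Fix $x\ne0$ and close all sites except $0$ and $x$. This leaves a symmetric matrix with
diagonal entries $a,b$ and off-diagonal entry $m$, and
$\sigma_x=b+m^2\omega_0/(1-a\omega_0)$. Write $\sigma_x'$ for the derivative in $\omega_0$.
Inverting the $2\times2$ matrix gives
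\[
R_{00}-1=\frac{a\omega_0}{1-a\omega_0}+\frac{\omega_0\omega_x\sigma_x'}{1-\omega_x\sigma_x},
\qquad |R_{x0}|^2=\frac{|\sigma_x'|}{|1-\omega_x\sigma_x|^2}.
\]
The averages of $(R_{00}-1)\overline{(R_{xx}-1)}$ and of $|R_{x0}|^2$ over $\omega_x$ and
$\omega_0$ are therefore
\[
A_x=\frac1{2\pi i}\oint\frac{\bar\sigma\,d\sigma}{1-|\sigma|^2},\qquad
P_x=\frac1{2\pi}\oint\frac{|d\sigma|}{1-|\sigma|^2},
\]
taken along the circle traced by $\sigma_x$. Up to constant factors these are its hyperbolic
area and length. Moving the circle to $|\sigma|=\varrho$ by an automorphism of the disc gives
$A_x=\varrho^2/(1-\varrho^2)$ and $P_x=\varrho/(1-\varrho^2)$. Hence $A_x=F(P_x)$, where
$F(P)=\frac12(\sqrt{1+4P^2}-1)$ is convex and $F(P)\le P$. With $P(x)=\E|R_{x0}|^2$ we obtain
\[
(1-\eta)\chi_N(\eta)=\eta\Big[P(0)-1+\sum_{x\ne0}\E F(P_x)\Big].
\]
By (\ref{ward}), $\sum_xP(x)=1/\eta$. It follows that
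\[
\eta\sum_xF(P(x))-\eta\le\chi_N(\eta)\le1 .
\]

Apply (\ref{dirichlet}) to $M=\left(\begin{smallmatrix}rS_N&1\\1&0\end{smallmatrix}\right)$,
closing the first copy of the ring. On the second copy $M^\omega=R\omega$. Hence
$\psi'^TP\psi'\ge2\psi^T\psi'-\psi^T(1-r^2p)\psi$ for all real $\psi,\psi'$, with $P$ and $p$
read as convolution matrices. By (\ref{classical}),
\[
\hat P(k)\ge\frac1{1-r^2\hat p(k)}\ge\frac1{\eta+\beta|k|}.
\]
For $|\lambda|\le1$ one has $F(P)\ge\lambda P-\lambda^2/2$. At the site $x$ we use this with
$\lambda$ multiplied by the average of $e^{ikx}$ over the momenta $|k|\le\eta y<\pi$. There are
at least $N\eta y/2\pi$ such momenta, so Parseval's identity gives, for $0\le\lambda\le1$,
\[
\chi_N(\eta)+\eta\ge\frac\lambda{1+\beta y}-\frac{\pi\lambda^2}y .
\]
The choice $\lambda=1$, $y=\beta^{-1/2}$ gives at least $1-(1+\pi)\sqrt\beta$. The choice
$y=1/(1+\beta)$, $\lambda=y/4\pi$ gives at least $1/[16\pi(1+\beta)]$. This proves the first part
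of statement 1, and by (\ref{Hchi})
\begin{equation}\label{Hlower}
H(\eta)\ge\chi_\epsilon\log(1/\eta)-C_\epsilon .
\end{equation}
At large $\epsilon$ the bound has the order $1/\epsilon$ of the compressibility in
Ref.~\cite{ggw}.

{\it Eigenstates--}We first relate ${\cal H}_N$ to $H$. The spectrum is almost surely simple.
Indeed, a degenerate eigenvalue has an eigenvector that vanishes at any prescribed site $x$. It
then lies in a finite set independent of $\omega_x$, and such a set almost surely has zero
spectral measure at $x$.

With a complex $z$ in place of $r$, $\sigma_0(z)$ is a finite Blaschke product. By
(\ref{ward}), the nonzero weights $|\Psi_j(0)|^2$ are the values of $1/|d\sigma_0/dz|$ at the
solutions of $\omega_0\sigma_0(z)=1$. On the unit circle
$|d\sigma_0/dz|=\lim_{r\to1}\Gamma_0/\eta$. Averaging over $\omega_0$ and using rotation
invariance gives ${\cal H}_N=\E\log\lim_{r\to1}(\Gamma_0/\eta)$.

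Put $Z(r)=\sum_j|\Psi_j(0)|^2|1-re^{i\theta_j}|^{-2}$. Since $\E\log|1-\omega_0\sigma_0|=0$,
Eq.~(\ref{ward}) gives $\E\log Z(r)=\log(1/\eta)-H(\eta)$ and $\E\log Z(1)={\cal H}_N$. Also
\[
rZ(r)\le Z(1)\le Z(r)\prod_j\Big(1+\frac{(1-r)^2}{|1-e^{i\theta_j}|^2}\Big),
\]
and by rotation invariance the logarithm of the product has mean at most $CN\eta$. Hence
\begin{equation}\label{entropy}
{\cal H}_N=\log N-H(1/N)+O(1).
\end{equation}
With (\ref{Hchi}), this is a form of the relation $D_1+\chi=1$ conjectured by Bogomolny and
Giraud \cite{bg}. Equations (\ref{Hlower}) and (\ref{entropy}) complete statement 1. Statement 2
reduces to
\begin{equation}\label{Hupper}
H(\eta)\le(1-c\epsilon^2)\log(1/\eta)+C_\epsilon\qquad(N\ge1/\eta,\ \epsilon\le\epsilon_0).
\end{equation}

To prove (\ref{Hupper}) we show that a flat incoming wave is typically amplified by a power of
the length scale. Fix a source $h$, allow $|\omega_x|\le1$, and put
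\[
u=(1-rS_N\omega)^{-1}h,\qquad T=(rS_N)^\omega .
\]
If further entries $\omega'$ are placed on open sites, these become
\begin{equation}\label{update}
\tilde u=u+T\tilde Gu,\qquad \tilde T=T+T\tilde GT,\qquad\tilde G=\omega'(1-T\omega')^{-1}.
\end{equation}

Run independent planar Brownian motions from the points $\omega_y$ to the unit circle, and let
${\cal L}_x(\omega)$ be the mean final value of $\log|u_x|$. Then ${\cal L}_x(0)$ is the
disorder average of $\log|u_x|$. By the strong Markov property, the mean of ${\cal L}_x$ is
unchanged if we run some of the motions up to a stopping time. Since $u_x$ is holomorphic,
\[
{\cal L}_x(\omega)\ge\log|u_x(\omega)| .
\]
This is Herman's subharmonicity bound \cite{herman}. We shall improve it by $c\epsilon^2$ per
scale.

The constants are chosen in this order: $\delta$ small, $\Lambda$ large, $\rho$ and $\vartheta$
small, $\epsilon_0$ small, and $n_0=n_0(\epsilon)$ large. Both $\delta$ and $\rho$ are negative
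powers of $2$. The constants $c_*,C_*$ may depend on $\delta,\Lambda,\rho,\vartheta$, but not on
$\epsilon$ or the scale. We write $o(1)$ for an error that can be made as small as desired by the
choices that follow $\Lambda$. The differences of step $1$ and step $2$ are $\Delta$ and
$\nabla$. The latter handles the alternating term in (\ref{kernel}).

Let $I$ be an interval of $2^n$ sites, with the origin at its left end. Put $d=2^n/\delta$ and
$W=[-4d,4d]$. We call $\omega$ {\it regular at} $I$ if all of $W$ is open, $u_0\ne0$, and on $W$
the kernel $J_{xy}=T_{xy}-S(x-y)$ and the wave $u$ satisfy
\begin{equation}\label{regular}
d|\Delta u|\le\vartheta|u_0|,\qquad
d|J|+d^2|\Delta_xJ|+d^3|\Delta_x\Delta_yJ|\le\vartheta\epsilon .
\end{equation}
We claim that for some $\mu\ge c_*\epsilon^2$ and every such $\omega$,
\begin{equation}\label{claim}
\av{{\cal L}_x}_I\ge\av{\log|u_x|}_I+\mu(n-n_0),
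\end{equation}
where $\av{\cdot}_I$ is the average over $x\in I$. For $n\le n_0$ this follows from Herman's
bound. We treat $n>n_0$ by induction, in four steps.

{\it (i) One block.} Let $Y$ be an interval of $\ell=\rho d$ sites in $\Z$. Run the Brownian
motions on $Y$ from $0$, and let $G=\omega(1-S\omega)^{-1}$ with all other sites open. We have
$\|S_{YY}\|<1$. Otherwise $e^{-i\epsilon v}$ would be a ratio of trigonometric polynomials, and
would have a limit at $q=0$. So $G$ is holomorphic near the closed polydisc. Define
\[
f=\ell^{-1/2}1_Y,\qquad g=S^{1/2}f,\qquad L=\frac2{\epsilon\rho},\qquad
w=\frac{g^TGg+\frac12}L .
\]
The operator ${\cal F}=1+2S^{1/2}GS^{1/2}$ is the Cayley transform of the contraction
$S^{1/2}\omega S^{1/2}$, so $\re{\cal F}\ge0$. Thus $w=f^T{\cal F}f/2L$ is a conformal martingale
in the right half plane, started at $1/2L$. Put $\zeta=d^{i\epsilon}$. From
$|\hat f(q)|^2\le\min(\ell,C/\ell q^2)$ and $|v(q)+\log d|\le C+|\log|qd||$ we get
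$\|g-\zeta^{1/2}f\|\le C_*\epsilon$.

For functions on $Y$ use the norm $\|\phi\|_*=\max|\phi|+\ell\max|\nabla\phi|$. For $t\in Y$ let
$1_t$ be the indicator of the sites $y\ge t$ of $Y$ that have the parity of $t$. Let $A$ be the
matrix with the following columns: $\ell^{-1/2}1_t$ for the first two $t$, $\ell^{-1}1_t$ for
the other $t$, and the unit vector along $g1_Y-\zeta^{1/2}f$ (if this is nonzero). Then
$\|A\|_2^2\le4$. By telescoping, any $\phi$ equals $\sqrt\ell A\xi$ with
$\|\xi\|^2\le2\|\phi\|_*^2$. Put ${\cal N}=\|A^TGA\|_2$. As long as ${\cal N}\le\Lambda L$,
\begin{equation}\label{block}
|\phi^TG\phi'|\le\frac{4\Lambda d}\epsilon\|\phi\|_*\|\phi'\|_*,\qquad
\frac{\zeta\epsilon}{2d}1_Y^TG1_Y=w+o(1).
\end{equation}
We need two estimates, in which $w_\infty$ is the value of $w$ when all the motions on $Y$ have
ended:
\begin{equation}\label{two}
\mathbb P(\sup{\cal N}\ge\lambda)\le\frac{24}\lambda,\qquad
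\E\frac{4\re w_\infty}{|1+w_\infty|^2}\le C\epsilon^2\log\frac1\epsilon .
\end{equation}

The first is a maximal form of the weak-$L^1$ resolvent bound \cite{aenss}. We may assume
$\lambda\ge24$. Let $\Xi=B^*{\cal F}B$ with $B=(S^{-1/2}A,\,S^{1/2}\bar A)$, and let $\Xi_0$ be
its initial value. Then $\tr\Xi_0\le8$, and $2A^TGA$ is a block of $X=\Xi-\Xi_0$. Stop when the
nonnegative martingale $\tr\re\Xi$ reaches $\lambda$. This has probability at most $8/\lambda$.
Since $\tr X^2$ is holomorphic, its mean is zero. For the stopped process this gives
\[
\E\|\im X\|_2^2=\E\|\re X\|_2^2\le\E(\tr\re\Xi)^2\le8\lambda .
\]
By Doob's inequality, the stopped $\|X\|_2$ reaches $\lambda$ with probability at most
$16/\lambda$.

The second estimate says that the resonances of the block leak weakly. Add one open site $e$,
put $\gamma=1/(L+\frac12)$ and $s^2=\gamma(2-\gamma)$, and define the symmetric unitaries
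\[
V=1-\gamma(ee^T+ff^T)+is(ef^T+fe^T),\qquad M=(1\oplus S^{1/2})V(1\oplus S^{1/2}).
\]
Then $M_{ee}=1-\gamma$, $M_{ey}=isg_y$, and $M=S-\gamma gg^T$ on $\Z$. If $\phi$ and $M\phi$ are
both supported in $Y$, then $g^T\phi=0$ and $M\phi=S\phi$, which forces $\phi=0$. So
$\|M_{YY}\|<1$. After $Y$ is closed,
\[
M^\omega_{ee}=1-\gamma-\frac{s^2g^TGg}{1+\gamma g^TGg}=\frac{1-w}{1+w}.
\]
Apply (\ref{dirichlet}) with $\psi_e=1$, and with $\psi$ on $\Z$ a trapezoid supported in $Y$ that
equals $1$ except on two ramps of length $\epsilon\ell$. The left side of (\ref{dirichlet}) is
the mean in (\ref{two}). By (\ref{kernel}),
\[
\|[\psi,S^{1/2}]\|_2^2\le C\epsilon^2\sum_{j\ge1}j^{-2}\min(j^2/\epsilon\ell,\,j,\,\ell)
\le C\epsilon^2\log(1/\epsilon).
\]
Also $\|[\psi,V]\|_2^2\le8\gamma\|(1-\psi)f\|^2\le C\epsilon^2$. This proves (\ref{two}).

{\it (ii) Two blocks.} Take $Y_1=[d,d+\ell)$ and $Y_2=[3d,3d+\ell)$, with independent processes
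$G_i,w_i,{\cal N}_i$ as in (i). Put
\[
w^*=(12+164i)/169 .
\]
First run block 2 until $|w_2-1|=\delta$. Then run block 1 until $|w_1-w^*|=\delta$, and call
this time $\tau_1$. Continue block 1 until $|w_1-w^*|=1/20$. Stop earlier if the running block
has $|w_i|=2$ or ${\cal N}_i=\Lambda L$, or if all its motions have ended. Let $\tau$ be the
final time. Up to $\tau$ we have $|w_i|\le2$, and either $w_1=1/2L$ or $|w_2-1|\le\delta$. In
particular $|1+w_1w_2/4|\ge\frac12$.

Write $X=x/d$, $X_1=1$, $X_2=3$, and take $x\in W$ at distance at least $d/2$ from $Y_i$. By
(\ref{kernel}) and (\ref{regular}), the following hold in the norm $\|\cdot\|_*$ for functions of
$y\in Y_i$:
\begin{equation}\label{rows}
T_{xy}=\frac{i\zeta\epsilon}{2d}\Big(\frac1{|X-X_i|}+o(1)\Big),\quad
\nabla_xT_{xy}=\frac{i\zeta\epsilon}{d^2}\Big(\partial_X\frac1{|X-X_i|}+o(1)\Big),\quad
\|\Delta_xT_{xy}\|_*\le\frac{C\epsilon}{d^2}.
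\end{equation}
In (\ref{update}) we have $\tilde G=G(1-QG)^{-1}$, where $G=G_1\oplus G_2$. The matrix $Q$ equals
$T$ between the blocks and $J$ within each block.

Regard $QG$ as an operator on functions on $Y_1\cup Y_2$, with the norm $\|\cdot\|_*$ on each
block. By (\ref{regular}), (\ref{block}) and (\ref{rows}), up to $o(1)$ in operator norm it maps
$\phi$ to the function that equals $(i\zeta\epsilon/4d)1_{Y_2}^TG_2\phi$ on $Y_1$ and
$(i\zeta\epsilon/4d)1_{Y_1}^TG_1\phi$ on $Y_2$. This rank-two map has norm at most $C\Lambda$. On
functions constant on each block it acts as
$\frac i2\left(\begin{smallmatrix}0&w_2\\w_1&0\end{smallmatrix}\right)+o(1)$. Since
$|1+w_1w_2/4|\ge\frac12$, it follows that $\|(1-QG)^{-1}\|\le C\Lambda$.

Moreover $u/u_0=1+o(1)$ on the blocks. Solving the $2\times2$ system and using (\ref{rows}), we
find for $|x|\le d/2$
\begin{equation}\label{model}
\frac{\tilde u_x}{u_0}={\sf u}(X)+o(1),\qquad
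\frac d2\frac{\nabla\tilde u_x}{u_0}={\sf u}'(X)+o(1),\qquad
{\sf u}(X)=1+\frac{m_1}{1-X}+\frac{m_2}{3-X},
\end{equation}
where $m_j=(iw_j-w_1w_2/2)/(1+w_1w_2/4)$. The same bounds give, for $|x|,|y|\le d/2$,
\begin{equation}\label{rough}
d|\Delta\tilde u|\le C_*|u_0|,\qquad
d|\tilde J|+d^2|\Delta_x\tilde J|+d^3|\Delta_x\Delta_y\tilde J|\le C_*\epsilon .
\end{equation}

The function ${\sf u}$ has two properties that we need. First,
\begin{equation}\label{zero}
{\sf u}(0)=\frac{1+iw_1+\frac i3w_2-\frac5{12}w_1w_2}{1+w_1w_2/4},\qquad
{\sf u}(0)\big|_{w_2=1}=\frac{(i-\frac5{12})(w_1-w^*)}{1+w_1/4}.
\end{equation}
So ${\sf u}(0)$ vanishes at $(w^*,1)$, a point in the interior of both half planes. No single
block gives such a zero. It exists because the distance between the blocks lies between their
two distances from the origin.

Second, the zero is simple in $X$. We have ${\sf u}(0)-{\sf u}'(0)=1+\frac29m_2$, and up to time
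$\tau$ we have $|m_2|\le2+O(\delta)$. Hence $|{\sf u}(0)|\ge\frac14$ or
$|{\sf u}'(0)|\ge\frac14$.

Make the errors in (\ref{model}) smaller than $\delta$. For $0\le x\le2\delta d$ the two left
sides then equal ${\sf u}(0)+O(\delta)$ and ${\sf u}'(0)+O(\delta)$. In the first case,
$|\tilde u/u_0|\ge\frac15$ on this range. In the second, a fixed real projection of
$\tilde u/u_0$ increases by at least $1/3d$ at each step along the even sites, and likewise along
the odd sites. Put
\[
\hat u_x=\max(|\tilde u_x/u_0|,1/d).
\]
In both cases the $k$-th smallest value of $\hat u$ on $I$ is at least $ck/d$, so
\begin{equation}\label{sublevel}
\av{\log\min(1,\hat u_x)}_I\ge\log\delta-C\qquad\text{up to time }\tau .
\end{equation}
Also, at most $C$ sites of $I$ are {\it exceptional}, meaning that $|\tilde u_x/u_0|<1/d$.

{\it (iii) The gain.} The function $\Upsilon=\av{\log\hat u_x}_I$ is bounded and
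plurisubharmonic in the new phases, so it is a submartingale.

We bound the probability $p_i$ that block $i$, when run, reaches its target disc of radius
$\delta$. Let ${\sf h}$ be harmonic in the half disc $\{\re w>0,|w|<2\}$ with the target removed,
equal to $1$ on the target and $0$ on the rest of the boundary. The maximum principle gives
${\sf h}\le C\re w$. Hopf's lemma gives ${\sf h}(1/2L)\ge c_\delta/L$, with $c_\delta>0$ depending
only on $\delta$. By optional stopping and (\ref{two}),
\[
p_i\ge\frac{c_\delta}L-\frac{24}{\Lambda L}-C\epsilon^2\log\frac1\epsilon .
\]
The disc $|w-w^*|\le1/20$ lies in $\{\re w\ge1/50,\ |w|<2\}$. So, by (\ref{two}) again, block 1
reaches its target and then stops inside this disc with probability at most
$24/\Lambda L+C\epsilon^2\log(1/\epsilon)$. Recall that $1/L=\epsilon\rho/2$. For $\Lambda$ large
and then $\epsilon$ small, this probability is at most $c_\delta/4L$, while $p_i\ge c_\delta/2L$.

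By (\ref{zero}), $\Upsilon\le\log\delta+C$ at time $\tau_1$. If the last stage is completed, then
$\Upsilon\ge-C$ at time $\tau$. If it is not, then $\Upsilon\ge\log\delta-C$ by
(\ref{sublevel}). We use the submartingale property up to $\min(\tau_1,\tau)$ and these bounds
afterwards:
\begin{equation}\label{gain}
\E\Upsilon(\tau)-\Upsilon(0)\ge p_1p_2\Big(\frac12\log\frac1\delta-C\Big)\ge c_*\epsilon^2 .
\end{equation}
The constant $C$ here does not depend on $\delta$, so the last inequality holds once $\delta$ is
small.

{\it (iv) Iteration.} Consider the configuration at time $\tau$. If $x$ is exceptional, take the
open site $y=x+2\lfloor\sqrt d\rfloor$. By the monotonicity found in (ii),
$|\tilde u_y/u_0|\ge c/\sqrt d$. By (\ref{kernel}) and (\ref{rough}),
$|\tilde T_{xy}|\ge c\epsilon/\sqrt d$. Close the site $y$ alone. Jensen's formula and
$|\tilde T_{yy}|\le1$ give
\[
{\cal L}_x\ge\log\max\big(|\tilde u_x|,\,|\tilde T_{xy}\tilde u_y-\tilde T_{yy}\tilde u_x|\big)
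\ge\log\tfrac12|\tilde T_{xy}\tilde u_y|\ge\log(c\epsilon|u_0|\hat u_x).
\]

Call a dyadic subinterval $I'\subset I$ of length $2^{n'}\ge2$ {\it admissible} if
\[
2^{n'-n}\le s_0\min\big(1,\min_{I'}|\tilde u/u_0|\big).
\]
By (\ref{rough}) we can fix $s_0\le1/16$, independent of $\epsilon$ and $n$, so that the new
configuration is regular at every admissible interval. Such intervals contain no exceptional
site.

Partition $I$ into maximal admissible intervals and single sites. Let $2^{n'(x)}$ be the length
of the piece containing $x$. The dyadic parent of this piece is not admissible, and by
(\ref{rough}) $\tilde u/u_0$ varies on the parent by at most $C_*2^{n'(x)-n}$. Since also
$2^{n'(x)-n}\ge1/d$, we get $2^{n'(x)-n}\ge c_*\min(1,\hat u_x)$. By (\ref{sublevel}),
$\av{n-n'(x)}_I\le C_*$.

Apply the induction hypothesis to the admissible pieces. On the single sites use Herman's bound,
or the bound above if the site is exceptional. At time $\tau$ this gives
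\[
\av{{\cal L}_x}_I\ge\log|u_0|+\Upsilon(\tau)-C2^{-n}\log(C/\epsilon)+\mu(n-n_0)-\mu C_* .
\]
Take the mean and use (\ref{gain}), noting that $\log|u_0|+\Upsilon(0)=\av{\log|u_x|}_I$. Choose
$n_0$ so large that the third term is at most half of the gain $c_*\epsilon^2$, and put
$\mu=c_*\epsilon^2/2C_*$. This proves (\ref{claim}).

We now derive (\ref{Hupper}). Choose $d$ within a factor $2$ of $\eta^{-1/5}$, and take $h=1_W$.
For $\omega=0$ we have $u=h$ and $|J|\le C\eta(d+\log(1/\eta))$ on $W$. So $\omega=0$ is regular
for small $\eta$, and (\ref{claim}) gives
\[
\av{\E\log|u_x|}_I\ge\mu(n-n_0).
\]
The terms of the Neumann series for $u$ are orthogonal in the mean, so
$\E\|u\|^2=|W|/\eta$. Also $u_x=u_x^{\circ}/(1-\omega_x\sigma_x)$, where $u_x^\circ$ does not
depend on $\omega_x$. Averaging over $\omega_x$ gives $\E\log|u_x|=\E\log|u_x^\circ|$ and
$\E|u_x|^2=\E[|u_x^\circ|^2/\Gamma_x]$. By concavity of the logarithm,
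\[
2\mu(n-n_0)+H(\eta)\le\Big\langle\E\log\frac{|u_x^\circ|^2}{\Gamma_x}\Big\rangle_I
\le\log\frac{|W|}{|I|\eta}\le\log\frac9{\delta\eta}.
\]
Since $n=\frac15\log_2(1/\eta)+O(1)$, this is (\ref{Hupper}). Statement 2 follows from
(\ref{Hchi}) and (\ref{entropy}).

{\it Infinite lattice--}As $N\to\infty$, $S_N$ converges strongly to $S$. At fixed $\eta$,
$\Gamma_0$ therefore converges, and (\ref{Hlower}) and (\ref{Hupper}) hold on $\Z$. Put
$\eta_n=2^{-n}$ and
\[
\alpha_n(x)=\frac{\log\Gamma_x(\eta_n)}{\log\eta_n}\in[0,1].
\]
We show that the upper and lower limits of $\alpha_n(0)$ are not random.

Choose $x\ne0$ with $S(x)\ne0$, and let $M$ be the $2\times2$ matrix with entries $a,b,m$ used
above. As a function of complex $z$ in place of $r$, the entry $m=zS(x)+O(z^2)$ is bounded and
not identically zero. By rotation invariance it almost surely has a nonzero limit as $r\to1$.
With $\Omega=1-M^*M\ge0$ and $\xi=(1-b\omega_x,\,m\omega_x)^T$, flux conservation reads
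\[
\Gamma_0=\frac{\xi^*\Omega\xi}{|1-b\omega_x|^2}.
\]
The numerator and denominator are nonnegative trigonometric polynomials of degree one in
$\omega_x$. The mean of the numerator lies between $\frac12|m|^2\tr\Omega$ and $2\tr\Omega$, and
that of the denominator between $1$ and $2$. Such a polynomial is at most twice its mean. It is
at least $n^{-4}$ times its mean outside a set of probability $Cn^{-2}$. By the Borel--Cantelli
lemma, $\log\Gamma_0=\log\tr\Omega+O(\log n)$ almost surely, and the same holds for $\Gamma_x$.

Hence the upper and lower limits of $\alpha_n(0)$ are invariant under the shift by $x$, and by
ergodicity they are constants. Fatou's lemma, (\ref{Hlower}) and (\ref{Hupper}) now give, almost
surely,
\[
\limsup\alpha_n(0)\ge\chi_\epsilon,\qquad
\liminf\alpha_n(0)\le1-c\epsilon^2\quad\text{if }\epsilon\le\epsilon_0 .
\]
By rotation invariance and Fubini's theorem, these bounds hold almost surely along the radius
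$z=re^{i\theta}$ for almost every $\theta$.

The Poisson integral of the spectral measure at $0$ is $\Gamma_0/|1-\omega_0\sigma_0|^2$. Its
denominator has a nonzero radial limit almost everywhere, and its numerator tends to zero along a
subsequence. So the absolutely continuous part vanishes.

For the point spectrum we use the Simon--Wolff argument \cite{sw}. At an atom of mass $m_0$ the
Poisson integral is at least $m_0/\eta$. It is always at most $4/\Gamma_0$, so at an atom
$\Gamma_0\le4\eta/m_0$. For $\epsilon\le\epsilon_0$ the atoms are therefore confined to a Lebesgue
null set that does not depend on $\omega_0$. The $\omega_0$-average of the spectral measure is
uniform, so almost surely there are no atoms. The same applies at every site, which proves
statement 3.

To conclude, a weak logarithmic singularity makes the random-phase rotor critical, whatever the
smooth even part of the potential. The information dimension is strictly between $0$ and $1$, the
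level statistics are intermediate, and the spectrum is singular continuous. Several questions
remain open. The proofs use independent phases and do not cover the quadratic phases of
Ref.~\cite{ggw}. Positivity of $D_1$ is proved only for small $\epsilon$, and we do not determine
the other dimensions $D_q$. Finally, the bounds $c\epsilon^2$ and $C\epsilon$ do not match.
First-order resonance counting \cite{levitov,bg2} suggests a dimension linear in $\epsilon$,
whereas the gain in (\ref{gain}) needs two resonances at once. We do not know which order is the
true one.

\begin{thebibliography}{99}
\bibitem{evers} F. Evers and A. D. Mirlin, Rev. Mod. Phys. {\bf 80}, 1355 (2008).
\bibitem{fishman} S. Fishman, D. R. Grempel, and R. E. Prange, Phys. Rev. Lett. {\bf 49}, 509 (1982).
\bibitem{levitov} L. S. Levitov, Phys. Rev. Lett. {\bf 64}, 547 (1990).
\bibitem{prbm} A. D. Mirlin, Y. V. Fyodorov, F.-M. Dittes, J. Quezada, and T. H. Seligman,
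Phys. Rev. E {\bf 54}, 3221 (1996).
\bibitem{ggw} A. M. Garc\'{\i}a-Garc\'{\i}a and J. Wang, Phys. Rev. Lett. {\bf 94}, 244102 (2005);
cond-mat/0412367.
\bibitem{clg} W. Chen, G. Lemari\'e, and J. Gong, arXiv:2307.00999.
\bibitem{cl} W. Chen and Y. Liao, arXiv:2608.17649.
\bibitem{deng} X. Deng, V. E. Kravtsov, G. V. Shlyapnikov, and L. Santos, arXiv:1706.04088.
\bibitem{nosov} P. A. Nosov, I. M. Khaymovich, and V. E. Kravtsov, arXiv:1810.01492.
\bibitem{am} M. Aizenman and S. Molchanov, Commun. Math. Phys. {\bf 157}, 245 (1993).
\bibitem{js} H. Jiang and Y. Shi, arXiv:2612.05335.
\bibitem{fyy} J. Fan, F. Yang, and J. Yin, arXiv:2604.12248.
\bibitem{erdelyi} A. Erd\'elyi, {\it Asymptotic Expansions} (Dover, New York, 1956), Sec.~2.8.
\bibitem{buttiker} M. B\"uttiker, Phys. Rev. B {\bf 33}, 3020 (1986).
\bibitem{openai} OpenAI, {\it Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every
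Positive Disorder}, preprint (2026), github.com/openai/math, lemma ``Conditional single-port
comparison''.
\bibitem{ckl} J. T. Chalker, V. E. Kravtsov, and I. V. Lerner, cond-mat/9609039.
\bibitem{bg} E. Bogomolny and O. Giraud, arXiv:1011.3686.
\bibitem{herman} M. R. Herman, Comment. Math. Helv. {\bf 58}, 453 (1983).
\bibitem{aenss} M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker, and G. Stolz,
Invent. Math. {\bf 163}, 343 (2006).
\bibitem{sw} B. Simon and T. Wolff, Commun. Pure Appl. Math. {\bf 39}, 75 (1986).
\bibitem{bg2} E. Bogomolny and O. Giraud, arXiv:1106.5898.
\end{thebibliography}
\end{document}
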